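\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\V{{\mathbb V}}
\def\A{{\mathcal A}}
\def\D{{\mathcal D}}
\def\H{{\mathcal H}}
\def\K{{\mathcal K}}
\def\L{{\mathcal L}}
\def\M{{\mathcal M}}
\def\X{{\mathcal X}}
\def\h{{\mathfrak h}}
\def\Mbar{\overline{\M}}
\def\Qbar{\overline{\Q}}
\def\Fbar{\overline{\F}}
\def\Cbar{\overline{C}}
\def\Ybar{\overline{Y}}
\def\Dtilde{\widetilde{D}}
\def\etatilde{\tilde\eta}
\def\ct{{\mathrm{ct}}}
\def\CH{{\mathrm{CH}}}
\def\IC{{\mathrm{IC}}}
\def\GL{{\mathrm{GL}}}
\def\SL{{\mathrm{SL}}}
\def\Sp{{\mathrm{Sp}}}
\def\bil#1#2{\langle #1,#2\rangle}
\newcommand\Gr{\operatorname{Gr}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\dv{\operatorname{div}}
\newcommand\per{\operatorname{per}}

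\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{bigtheorem}{Theorem}
\newtheorem{bigcor}[bigtheorem]{Corollary}

\begin{document}

\title[The Tautological Ring Depends on the Characteristic]{The Tautological Ring of the Moduli Space of Curves Depends on the Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}


\keywords{moduli space of curves, tautological ring, positive characteristic, heights, Eisenstein series}

\maketitle

\section{Introduction}

This paper is about the way in which tautological relations on $\Mbar_{g,n}$, the moduli stack of stable $n$-pointed curves of genus $g$, vary with the ground field. The tautological ring $R^\ast(\Mbar_{g,n})_k$ is the subring of the rational Chow ring of $\Mbar_{g,n}\otimes k$ spanned by the decorated boundary strata. It depends only on the characteristic of $k$. Since $\Mbar_{g,n}$ is smooth and proper over $\Z$, for each prime $p$ there are surjections
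$$
R^\ast(\Mbar_{g,n})_\Q \longrightarrow R^\ast(\Mbar_{g,n})_{\F_p}
\longrightarrow RH^\ast(\Mbar_{g,n}).
$$
The first is reduction modulo $p$. The target of the second is the tautological cohomology, which is the same in all characteristics.

Is the tautological ring itself the same in all characteristics? It is when $g\le 1$ \cite{keel,pandharipande,petersen:one}, in codimension one \cite{moriwaki}, and for the small values of $(g,n)$ treated by Canning and Larson \cite{canning-larson}. We show that for all but finitely many $(g,n)$ with $g\ge2$ it is not.

\begin{bigtheorem}
\label{general}
Suppose that $g\ge 2$ and $n\ge 14$, or that $g\ge 107$ and $n\ge 0$. Then there is a non-zero element of $R^\ast(\Mbar_{g,n})_\Q$ whose reduction modulo $p$ is zero for every prime $p$. In particular,
$$
\dim R^\ast(\Mbar_{g,n})_{\F_p} < \dim R^\ast(\Mbar_{g,n})_\Q
\quad\text{for every }p.
$$
\end{bigtheorem}

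Pixton \cite{pixton} conjectured that his $3$-spin relations span all tautological relations. Janda \cite{janda} proved that they hold in the Chow ring in characteristic zero. The element in Theorem~\ref{general} therefore lies outside their span.

\begin{bigcor}
\label{pixton}
For these $(g,n)$ and in every positive characteristic, the $3$-spin relations do not span the tautological relations in the Chow ring of $\Mbar_{g,n}$.
\end{bigcor}

These results may be compared with three recent ones. A preprint of OpenAI \cite{openai} gives a relation in the Chow ring outside Pixton's span, in genus $10^{60}$ with $3\binom{10^{60}}{3}$ markings. Canning, Kong, Pandharipande, Petersen, Pixton and Schmitt \cite{six} found a relation $Q$ in the \emph{cohomology} of $\Mbar_{2,14}$ outside Pixton's span, and showed that a conjecture of Harder implies that $Q$ is non-zero in the Chow ring. Kong \cite{kong} constructed from $Q$ a class on $\Mbar_{4,27}$, outside Pixton's span, which vanishes in the Chow ring if the Bloch--Beilinson conjecture holds. Corollary~\ref{pixton} gives unconditional new Chow relations in every genus $g\ge2$, and Theorem~\ref{general} says that they exist only in positive characteristic.

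Theorem~\ref{general} is deduced in Section~\ref{gluing} from its first case.

\begin{bigtheorem}
\label{main}
There is a $\Q$-linear combination $Z$ of codimension $9$ boundary strata of $\Mbar_{2,14}$, all parametrizing curves with only rational components, such that
\begin{enumerate}
\item $Z=0$ in $\CH^9(\Mbar_{2,14}\otimes\F_p)$ for every prime $p$;
\item $Z\neq 0$ in $\CH^9(\Mbar_{2,14}\otimes\Q)$.
\end{enumerate}
\end{bigtheorem}

The class $Z$ is obtained from the curve of abelian surfaces $E_0\times E$, where $E_0$ is fixed. Modulo $p$ we may take $E_0$ to be supersingular. The Hecke operator $T_p$ then multiplies the class by $2p(p+1)$, because the remaining terms cancel in pairs. In characteristic zero the archimedean height of the class is a non-zero multiple of $L'(f,9)$, where $f=\sum a_nq^n$ is the normalized cusp form of level one and weight $18$. The operator $T_p$ multiplies this height by $p+p^2+a_p/p^7$. The two multipliers differ, and this gives both assertions.

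That the constant term of an Eisenstein series should give such a height is an idea of Harder \cite{harder}; see also \cite[\S2]{petersen:local}. The projector of Section~\ref{projector} is a form of Wildeshaus' intersection motive \cite{wildeshaus}. The calculation modulo $p$ is in the spirit of the congruence relation of \cite[Ch.~VII]{faltings-chai}.

By (1), $Z$ is homologically trivial. So the proof also shows that the tautological ring does not inject into cohomology in characteristic zero, as predicted in \cite{six}. We expect that $Z$ is a multiple of $Q$, but neither prove nor use this. We obtain no new Chow relation in characteristic zero.

\section{Preliminaries}

Chow groups and cohomology have rational coefficients unless otherwise indicated. Moduli spaces are stacks, and over $\C$ they are regarded as orbifolds. Specialization of cycle classes commutes with proper pushforward, flat pullback, Chern classes and intersection products, also with supports \cite[\S20.3]{fulton}.

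Set $X=\Mbar_{2,14}$. It has relative dimension $17$ over $\Z$. Let
$$
S=\A_2\sqcup B\sqcup\{\infty\}
$$
be the minimal compactification of the moduli space of principally polarized abelian surfaces over $\Z$, where $B$ is the affine $j$-line \cite[V.2.3]{faltings-chai}. The Torelli map extends to $\pi:X\to S$. Set
$$
U=\pi^{-1}(\A_2),\quad D=\pi^{-1}(B),\quad \Sigma=\pi^{-1}(\infty),\quad
X^\circ=X-\Sigma,\quad S^\circ=S-\{\infty\}.
$$
Thus $U=\M_{2,14}^\ct$ is the locus of curves of compact type. It is flat over the stack $\M_2^\ct\cong\A_2$. The locus $\Sigma$ consists of the curves with only rational components. Gluing two markings gives a finite map
$$
\iota:\Dtilde:=\M_{1,16}^\ct\to X^\circ
$$
with image $D$. Fiber products of gluing maps are disjoint unions of products of moduli spaces \cite[App.~A]{graber-pand}.

\begin{lemma}
\label{rational}
Over $\Qbar$, the group $\CH_d(\Sigma)$ is spanned by boundary strata. The cycle map identifies it with $W_{-2d}H_{2d}(\Sigma(\C))$.
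\end{lemma}

\begin{proof}
There is a finite surjection $\widetilde\Sigma\to\Sigma$ such that $\widetilde\Sigma$ and $\widetilde\Sigma\times_\Sigma\widetilde\Sigma$ are disjoint unions of products of spaces $\Mbar_{0,k}$. Each of the two groups is the cokernel of the difference of the two pushforwards from $\widetilde\Sigma\times_\Sigma\widetilde\Sigma$ to $\widetilde\Sigma$, by \cite[Thm.~1.8]{kimura:frac} and \cite[\S8.2]{deligne}. On these products, Chow groups and homology agree and are spanned by strata \cite{keel}.
\end{proof}

We use correspondences relative to $S^\circ$ \cite{corti-hanamura}. If $M$ and $M'$ are smooth over the ground field and proper over $S^\circ$, a correspondence from $M$ to $M'$ is a Chow class on $M\times_{S^\circ}M'$. It acts on Chow groups with supports over any closed subset of $S^\circ$, and on higher Chow groups over any open subset. Over $\C$ it induces a morphism of direct images in the derived category of mixed Hodge modules \cite{saito}, which we call its realization. Set $\K=R\pi_\ast\Q_{X^\circ}$.

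Let $\X\to\A_2$ be the universal abelian surface and let $H$ be the local system of its first cohomology groups. The primitive part $\V$ of $\Lambda^2H(1)$ has rank $5$ and weight $0$, and carries a quadratic form. Let
$$
V\subset\V^{\otimes7}\subset H^{\otimes14}(7)
$$
be the local system of traceless symmetric tensors. It has highest weight $(7,7)$ for $\Sp_4$ and Hodge weight $0$.

For each marking $x_i$, twist $\mathcal O(2x_i)\otimes\omega^{-1}$ by components of the curve so that it has multidegree zero. This defines a map $\alpha:U\to\X^{14}$ over $\A_2$. Pullback gives
$$
\alpha^\ast:V(-7)[-14]\to\K|_{\A_2}.
$$
Its composite with its Poincar\'e dual is a non-zero scalar on $V(-7)[-14]$. So its image is a direct summand, with a self-dual projector.

This projector is algebraic. By invariant theory, the invariant tensor in $V\otimes V\subset H^{\otimes28}(14)$ is a polynomial in the first Chern classes of the rigidified Poincar\'e bundles on $\X^{28}$. The polynomial has degree one under multiplication by an integer on each of the $28$ factors, so its class lies in the Leray summand $H^0(\A_2,H^{\otimes 28}(14))$. A multiple of its pullback to $U\times_{\A_2}U$ is thus a correspondence $e$ whose realization is the projector.

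\section{Some Boundary Cohomology}

In this section the ground field is $\C$. Let $u:\A_2\to S^\circ$ be the inclusion, and let $\IC$ be the intersection complex of $V$ on $S^\circ$, normalized to restrict to $V$ in degree $0$.

By \cite{burgos-wild}, the restriction of the direct image of $V$ to a boundary stratum, with its Hodge structure, is computed by the cohomology of the unipotent radical of the corresponding parabolic subgroup, together with that of an arithmetic subgroup of the linear part of its Levi quotient. Kostant's theorem gives the following highest weights for the cohomology of the unipotent radical in degree $i$.
$$
\begin{array}{c|cc|cc}
i&\text{along }B&\text{Hodge weight}&\text{at }\infty&\text{Hodge weight}\\ \hline
0&(7,7)&-7&(7,7)&-14\\
1&(6,8)&-6&(7,-9)&2\\
2&(-10,8)&10&(6,-10)&4\\
3&(-11,7)&11&(-10,-10)&20
\end{array}
$$
Along $B$, the entry $(k,l)$ corresponds to the $l$th symmetric power of the standard local system. At $\infty$ it is a representation of $\GL_2$. In particular,
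\begin{equation}
\label{avoid}
\Gr^W_{i+1}(R^iu_\ast V)_b=0\quad\text{for all $i$ and all }b\in B.
\end{equation}

Let $\L$ be a small punctured neighbourhood of $\infty$ in $S$. Up to homotopy, $\L\cap\A_2$ is a bundle over $\GL_2(\Z)\backslash\h_1$ whose fiber is the torus $N(\Z)\backslash N(\R)$. Here $\h_g$ is the Siegel upper half space and $N$ is the group of symmetric $2\times2$ matrices.

\begin{lemma}
\label{link}
The space $\Gr^W_4H^3(\L,\IC)$ has dimension at most one. An element of $H^3(\L,\IC)$ whose restriction to the torus is zero lies in $W_4$.
\end{lemma}

\begin{proof}
Since $\IC=\tau_{\le1}Ru_\ast V$, the kernel of $H^3(\L,\IC)\to H^3(\L\cap\A_2,V)$ is a quotient of $H^0(\L\cap B,R^2u_\ast V)$. This has weight $10-8=2$. The graded pieces of $H^3(\L\cap\A_2,V)$ are
$$
H^1\big(\GL_2(\Z),\Sym^{16}\otimes\det{}^{-10}\big)
\quad\text{and}\quad
H^0\big(\GL_2(\Z),\det{}^{-10}\big),
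$$
of weights $4$ and $20$. The second is detected on the torus. The first is the part of the three-dimensional space $H^1(\SL_2(\Z),\Sym^{16})$ fixed by $\mathrm{diag}(1,-1)$. This element acts by $-1$ on the Eisenstein line and has both eigenvalues on the cuspidal plane. So the fixed part is a line.
\end{proof}

\section{A Projector}
\label{projector}

\begin{proposition}
\label{theta}
Over $\Qbar$ there is a correspondence $\Theta\in\CH_{17}(X^\circ\times_{S^\circ}X^\circ)$ such that
\begin{enumerate}
\item $\Theta\circ\iota=0$ as a correspondence from $\Dtilde$ to $X^\circ$;
\item the restriction of $\Theta$ to $U$ is a polynomial in $e$ with the same realization as $e$;
\item the realization of $\Theta$ is a projector onto a summand $\IC(-7)[-14]$ of $\K$.
\end{enumerate}
\end{proposition}

\begin{proof}
Set $\Dtilde^{(2)}=\Dtilde\times_X\Dtilde$. The fibers of $\Dtilde$ and $\Dtilde^{(2)}$ over $B$ are built from powers of the elliptic curve by blowing up diagonals, taking products with spaces $\Mbar_{0,k}$, and dividing by finite groups. Fix a general $b\in B(\C)$. We have two facts.
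\begin{itemize}
\item[(a)] Monodromy acts semisimply on the homology of the fibers over $b$. Every equivariant linear map of even degree between these homology groups comes from a correspondence over $B$. This is the invariant theory of $\SL_2$.
\item[(b)] A degree zero self-correspondence of $\Dtilde$ that acts trivially on $H_\ast(\Dtilde_b)$ is nilpotent. Indeed, by \cite{kimura:finite} a power of it vanishes at the generic point of $B$. That power is supported on finitely many fibers, and so has square zero.
\end{itemize}

Let $\Theta_0$ be any extension of $e$ to $X^\circ$. The inverse image in $X$ of a slice transverse to $B$ at $b$ has dimension $16$. So there is an exact sequence of mixed Hodge structures
$$
(R^{m-1}u_\ast u^\ast\K)_b\to H_{32-m}(D_b)(-16)\to H^m(D_b)
$$
on which $\Theta_0$ acts. The middle term has weights $\ge m$. Its part of weight $m$ is the image of $\iota_\ast:H_{32-m}(\Dtilde_b)(-16)\to H_{32-m}(D_b)(-16)$. The transpose $\iota^t$ acts as the second arrow followed by pullback to $\Dtilde_b$.

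Suppose that $\iota^t\iota_\ast x=0$. The kernel of $H^m(D_b)\to H^m(\Dtilde_b)$ is $W_{m-1}$ \cite[8.2.5]{deligne}. By strictness, $\iota_\ast x$ maps to zero in $H^m(D_b)$, and so lifts to $W_m$ of the first term. There $\Theta_0$ acts as $e$, which factors through $(R^{m-15}u_\ast V)_b(-7)$. By (\ref{avoid}) it is zero on $\Gr^W_m$. Hence $\Theta_0\iota_\ast x=0$.

By (a), there is therefore a self-correspondence $c$ of $\Dtilde$ such that $\Theta_0\iota$ and $\iota c\iota^t\iota$ agree on $H_\ast(\Dtilde_b)$. Set $\Theta_1=\Theta_0-\iota c\iota^t$. It still restricts to $e$.

Since $\Dtilde\to D$ is proper and surjective, $\Theta_1\iota=\iota r$ for some self-correspondence $r$ of $\Dtilde$. The image of $r$ on $H_\ast(\Dtilde_b)$ lies in $\ker\iota_\ast$. This kernel is the image of the difference $d$ of the two projections $\Dtilde^{(2)}\to\Dtilde$ \cite[\S8.2]{deligne}. By (a), there is a correspondence $r'$ such that $r-dr'$ acts trivially on $H_\ast(\Dtilde_b)$. As $\iota d=0$ in the Chow group, (b) gives
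$$
\Theta_1^k\iota=\iota(r-dr')^k=0\quad\text{for large }k.
$$

The realization of $\Theta_1^k$ is algebraic over $\Q$. For the algebra of endomorphisms of the underlying complex of sheaves is finite dimensional, and the endomorphisms of the pure complex $\K$ that vanish on the underlying complex form a nilpotent ideal. Let $\Theta$ be a polynomial in $\Theta_1^k$, without constant term, whose realization is the projector onto the generalized eigenspace for $1$. Then (1) and (2) hold.

By the decomposition theorem, the image of $\Theta$ is the sum of $\IC(-7)[-14]$ and a pure complex supported on $B$. If the latter were non-zero, it would contribute a non-zero class of lowest possible weight to $H_\ast(D_{b'})$ for some $b'\in B$. Such classes come from $\Dtilde_{b'}$, and $\Theta$ kills them by (1). This proves (3).
\end{proof}

The summand in (3) gives a map
$$
W_4H^3(\L,\IC)(-7)\to H^{17}(\pi^{-1}\L)\to H^{18}_\Sigma(X)=H_{16}(\Sigma)(-17).
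$$
Since the target has weights $\ge18$, this map factors through $\Gr^W_4$. By Lemmas~\ref{rational} and \ref{link}, its image is a subspace
$$
\Lambda\subset\CH_8(\Sigma),\qquad\dim\Lambda\le1.
$$

\section{The Cycles}
\label{cycles}

Let $\Gamma\to\A_2$ be proper, and let $v$ be a symmetric quasi-endomorphism of trace zero of the pullback of $\X$ to $\Gamma$. Let $P_v$ be the pullback of the first Chern class of the Poincar\'e bundle under $1\times v$. Its class on each fiber is an element of $\V$, which we also denote by $v$. For a $1$-cycle $z$ on $\Gamma$, define $[z,v]$ to be the pushforward to $U$ of
$$
\prod_{i=1}^7(\alpha_{2i-1},\alpha_{2i})^\ast P_v\ \cap\ [U\times_{\A_2}z].
$$
It is a class of dimension $8$ supported over the image of $z$. The construction commutes with specialization. Since $7$ is odd,
\begin{equation}
\label{odd}
[z,-v]=-[z,v].
\end{equation}

We use two families. The first is $\H=\M_{1,1}\times\M_{1,1}$, with the surfaces $E_1\times E_2$ and $v=(1,-1)$. Let $j_1$ be the $j$-invariant of $E_1$.

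The second is the stack $\H_p$ of triples $(E_1,E_2,G)$, where $G\subset(E_1\times E_2)[p]$ is a Lagrangian subgroup scheme. Over $\Z$ we take the closure of the generic fiber. It is proper over $\H$, and of degree $(p+1)(p^2+1)$. Map it to $\A_2$ by $(E_1\times E_2)/G$, and transport $v$ along the isogeny.

For an algebraic integer $j$, set
$$
W_j=[\dv_\H(j_1-j),v],\qquad T_pW_j=[\dv_{\H_p}(j_1-j),v].
$$
Let $Y$ be a $\Q$-linear combination of such classes. It has two properties.
\begin{itemize}
\item $Y$ is rationally equivalent to zero on $U$, as it is defined by principal divisors.
\item $Y$ is supported over a curve $C\subset\A_2$ whose closure $\Cbar$ in $S$ misses $\infty$, even over the ring of algebraic integers. This is because an elliptic curve with integral $j$-invariant has potentially good reduction everywhere.
\end{itemize}
Extend $Y$ to a class $\Ybar$ on $\pi^{-1}(\Cbar)$ and set
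$$
Z(Y)=\Theta^2\,\Ybar\in\CH_8(\pi^{-1}\Cbar).
$$
Two extensions differ by a class that comes from $\Dtilde$, so $Z(Y)$ is well defined. As $\Cbar$ is complete, $Z(Y)$ has an image in $\CH^9(X_{\Qbar})$.

\begin{proposition}
\label{line}
The class of $Z(Y)$ in $\CH^9(X_{\Qbar})$ lies in the image of $\Lambda$.
\end{proposition}

\begin{proof}
In $\CH_8(X^\circ)$ the class $\Ybar$ comes from $\Dtilde$, so $\Theta\Ybar=0$ there. By the localization sequence, $\Theta\Ybar$ is the boundary of an element $\kappa\in\CH^9(X^\circ-\pi^{-1}\Cbar,1)$. Then $\Theta\kappa$ has boundary $Z(Y)$ along $\pi^{-1}\Cbar$, and a boundary $Z'\in\CH_8(\Sigma)$ along $\Sigma$. So $Z(Y)=-Z'$ on $X$.

The homology class of $Z'$ is the image of $\Theta[\kappa]\in H^{17}(\pi^{-1}\L)$. The Betti class $[\kappa]$ lies in $W_{18}$. So $\Theta[\kappa]$ lies in $W_4H^3(\L,\IC)(-7)$, by Proposition~\ref{theta}(3). By Lemma~\ref{rational}, $Z'\in\Lambda$.
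\end{proof}

\section{Reduction Modulo $p$}

Fix $p$ and a place of $\Qbar$ above it. The Hasse invariant has a simple zero at each supersingular point of $\M_{1,1}\otimes\Fbar_p$. Choose algebraic integers $j^{(i)}$ and positive rational numbers $m_i$ such that $\sum m_i\dv(j-j^{(i)})$ reduces to its divisor. Set
$$
Y_p=\sum_i m_i\big(T_pW_{j^{(i)}}-2p(p+1)W_{j^{(i)}}\big).
$$

\begin{proposition}
\label{modp}
The specialization of $Z(Y_p)$ to characteristic $p$ is zero.
\end{proposition}

\begin{proof}
For $k=1,2$, let $\D_k$ be the divisor of the Hasse invariant of $E_k$ on $\H\otimes\Fbar_p$. Let $z_k$ be the intersection of its pullback with the cycle of the special fiber of $\H_p$. The specializations of $\sum m_iW_{j^{(i)}}$ and $\sum m_iT_pW_{j^{(i)}}$ are $[\D_1,v]$ and $[z_1,v]$. We shall show that
\begin{equation}
\label{congruence}
[z_1,v]=2p(p+1)[\D_1,v]
\end{equation}
as classes with supports. The analysis below shows that $\H_p$ has finite fibers over the general points of $\D_1$, and fibers of dimension at most one over the others. So $z_1$ is a proper intersection.

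\smallskip
\emph{Components on which $E_2$ is generically ordinary.}
If $E_1$ is supersingular and $E_2$ is ordinary, then $G$ is $\alpha_p\times\mu_p$ or $\alpha_p\times\Z/p$. Over the complete local ring of $\H$ at such a point, $\H_p$ is finite and splits into two corresponding pieces.

The Lagrangians in characteristic zero that specialize to $\alpha_p\times\mu_p$ are those contained in the connected part of the $p$-torsion. This part is the orthogonal complement of a line, so it contains $p+1$ Lagrangians. The two pieces therefore have degrees $p+1$ and $p^2(p+1)$ over $\H$.

The reduced curve on which $G=\alpha_p\times\mu_p$ has degree $1$ over $\D_1$. By the projection formula, it has multiplicity $p+1$ in $z_1$. Division by $G$ maps it by Frobenius, with degree $p$, onto $\{E_1^{(p)}\}\times\M_{1,1}$.

The reduced curve on which $G=\alpha_p\times\Z/p$ is parametrized by $E'=E_2/(\Z/p)$, and $E_2=E'^{(p)}$. It has degree $p$ over $\D_1$, and so multiplicity $p(p+1)$ in $z_1$. Division by $G$ maps it with degree $1$ onto $\{E_1^{(p)}\}\times\M_{1,1}$.

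In both cases $G$ is a product, so $v$ is transported to $v$. Frobenius permutes the supersingular points. These components therefore contribute $2p(p+1)[\D_1,v]$.

\smallskip
\emph{Components on which both curves are supersingular.}
Identify the polarized $p$-divisible groups of $E_1$ and $E_2$. The Dieudonn\'e module of $(E_1\times E_2)[p]$ has a basis $x_1,x_2,Fx_1,Fx_2$, on which Verschiebung is $\pm F$. A Lagrangian submodule is either $\langle Fx_1,Fx_2\rangle$, or is spanned by $x$ and $Fx$, where
$$
x\equiv x_1+\zeta x_2\mod\langle Fx_1,Fx_2\rangle,\qquad\zeta^{p+1}=-1.
$$
So the Lagrangians form $p+1$ projective lines, indexed by $\zeta$; compare \cite{moret-bailly}. The automorphisms of the polarized $p$-divisible group of $E_2$ multiply $\zeta$ by arbitrary $(p+1)$st roots of unity. They permute the lines transitively.

By the Serre--Tate theorem, these automorphisms act on the completion of $\H$ at the point, and on the base change of $\H_p$ to it. They preserve $\D_1$ and $\D_2$. Exchanging the two $p$-divisible groups also acts, and exchanges $\D_1$ and $\D_2$. It follows that all of the lines have one and the same multiplicity in $z_1$ and in $z_2$.

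Thus $z_1$ and $z_2$ have the same part $z$ supported on such lines. The involution $(E_1,E_2)\mapsto(E_2,E_1)$ of $\H_p$ exchanges $z_1$ and $z_2$, so it preserves $z$. It commutes with the map to $\A_2$ and takes $v$ to $-v$. By (\ref{odd}), $[z,v]=-[z,v]$. So $[z,v]=0$, which proves (\ref{congruence}).

\smallskip
The specialization of $\Ybar_p$ is a class supported over a complete curve in $S^\circ\otimes\Fbar_p$. By (\ref{congruence}) it vanishes, with supports, over $\A_2$. So it comes from fibers of $\Dtilde\to B$. The identity $\Theta\circ\iota=0$ specializes to characteristic $p$, and the result follows.
\end{proof}

\section{An Eisenstein Form}

Write points of $\h_2$ as $\tau=x+iy$. For $\tau$ in Siegel's fundamental domain, let $y_1\le y_2$ be the diagonal entries of $y$.

Forms with values in $V$ are bigraded by adding the type of the form to the Hodge type of its value \cite{zucker}. The inclusion $V\subset H^{\otimes14}(7)$ turns a $V$-valued form of type $(r,s)$ into an ordinary form of type $(r+7,s+7)$ on $\X^{14}$. Under this, the two components of $d$ become $\partial$ and $\bar\partial$, and we denote them accordingly. Norms are taken in the invariant metrics. The operator $T_p$ is the sum of the pullbacks over all Lagrangian subgroups, where $V$ is transported by the isogenies.

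\begin{proposition}
\label{eisenstein}
There is a real $V$-valued form $\eta$ of type $(1,1)$ on $\A_2(\C)$ with the following properties.
\begin{enumerate}
\item $\partial\bar\partial\eta=0$.
\item There is a constant $A$ such that $\eta$ and each of its invariant derivatives is $O\big((y_2/y_1)^{-m}y_2^A\big)$ for all $m$.
\item $T_p\eta=t_p\eta$, where $t_p=p+p^2+a_p/p^7$.
\item The integral $h(\tau_1)$ of $\bil\eta{v^7}$ over $\{\tau_1\}\times\SL_2(\Z)\backslash\h_1\subset\H(\C)$ is a non-zero constant.
\end{enumerate}
\end{proposition}

It suffices to construct a complex form with these properties, and to take its real or imaginary part. We do this in three steps.

\subsection{A closed form at the cusp}

Give $N(\R)$ the bilinear form
$$
(x,x')=2x_{12}x'_{12}-x_{11}x'_{22}-x_{22}x'_{11}.
$$
Identify $\V_\R$ with $\R\epsilon\oplus N(\R)\oplus\R\epsilon'$, where $\epsilon,\epsilon'$ is a hyperbolic pair. The Hodge line at $\tau$ is spanned by $\epsilon'+\tau-\frac12(\tau,\tau)\epsilon$. Translation by $x$ fixes $\epsilon$ and takes $w\in N(\R)$ to $w-(w,x)\epsilon$. On the diagonal matrices, $v$ is a multiple of $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Set
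$$
z=\frac{y_{12}+i\sqrt{\det y}}{y_{22}}\in\h_1,\qquad
w=\begin{pmatrix}z^2&z\\z&1\end{pmatrix}.
$$
Then $(w,w)=(w,y)=0$. So $w-(w,x)\epsilon$ is isotropic and of Hodge type $(0,0)$. Define
$$
\Omega_0=f(z)\,dz\wedge(w,dx)\,\big(w-(w,x)\epsilon\big)^7.
$$
This $V$-valued form is invariant under $N(\R)$. It is invariant under $\SL_2(\Z)$, since it has degree $8$ in $w$ and $f$ has weight $18$. It is closed, because its coefficients are holomorphic in $z$ and, for fixed $z$, the factor after $dz$ is an exact form in $x$.

Differentiating $(w,y)=0$ shows that $dz$ is a multiple of $(w,dy)$. So $dz\wedge(w,dx)$ is a multiple of $(w,d\tau)\wedge(w,d\bar\tau)$, and $\Omega_0$ has type $(1,1)$.

Set $\Omega=\Omega_0+\sigma^\ast\Omega_0$, where $\sigma=\mathrm{diag}(1,-1)\in\GL_2(\Z)$. The element $\sigma$ fixes $v$ and every diagonal $\tau=\mathrm{diag}(\tau_1,\tau_2)$. On this locus, with $\tau_1$ fixed, $z$ is imaginary, $(w,dx)=-z^2dx_{22}$, and $(w,v)$ is a constant multiple of $z$. Therefore
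\begin{equation}
\label{symbol}
\int_{\{\tau_1\}\times\Z\backslash\h_1}\bil\Omega{v^7}
=c_1\int_0^{i\infty}f(z)z^9\,dz=c_2L(f,10),
\end{equation}
where $c_1$ and $c_2$ are non-zero constants. This is non-zero, as the Euler product converges absolutely at $10$.

\subsection{The archimedean place}

Let $\Pi$ be the unitary automorphic representation of $\mathrm{PGL}_2$ generated by $f$. The Siegel parabolic of $\mathrm{PGSp}_4=\mathrm{SO}(3,2)$ has Levi subgroup $\mathrm{PGL}_2\times\GL_1$. Let $I(s)$ be the representation of $\Sp_4(\R)/\pm1$ obtained from $\Pi_\infty\otimes|\cdot|^s$ by normalized induction. For a Harish-Chandra module $M$, set
$$
C^i(M)=\Hom_K(\Lambda^i\mathfrak p,M\otimes V).
$$
This is an exact functor of $M$ with values in bigraded complexes.

The element of the center of the Levi subgroup that takes $\tau$ to $t\tau$ multiplies $\Omega$ by $t$. The square root of the modular character is $t^{3/2}$. So $\Omega$ is a cocycle in $C^2(I(-\frac12))$.

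The intertwining operator $M_\infty:I(\frac12)\to I(-\frac12)$ is holomorphic, and its image is the Langlands quotient. Every other constituent of $I(\pm\frac12)$ has a strictly smaller Langlands exponent \cite[Ch.~IV]{borel-wallach}. The infinitesimal character is $(\frac{17}2,\frac12)$. The non-zero exponents that it allows are
$$
(\tfrac12,0),\quad(\tfrac{17}2,0),\quad(4,4),\quad(\tfrac92,\tfrac92),\quad(\tfrac{17}2,\tfrac12),
$$
and ours is the smallest. So the other constituents are tempered. As the infinitesimal character is regular, they belong to the discrete series. For such a constituent $M$, we have $C^i(M)=0$ when $i\neq3$ \cite[II.3.1, II.5.3]{borel-wallach}.

It follows that $M_\infty$ is an isomorphism on $C^2$. Let $\eta_0\in C^2(I(\frac12))$ be the preimage of $\Omega$. It has type $(1,1)$. Since $\Omega$ is closed, $d\eta_0$ lies in $C^3(\ker M_\infty)$, and so does each of its two components. But $C^4(\ker M_\infty)=0$. Hence
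\begin{equation}
\label{harmonic}
\partial\bar\partial\eta_0=0.
\end{equation}

\subsection{The Eisenstein series}

Consider the Eisenstein series attached to $\Pi\otimes|\cdot|^s$ that is spherical at all finite places. Its constant term along the Klingen parabolic vanishes. By the formula of Langlands and Gindikin--Karpelevich, the second term of its constant term along the Siegel parabolic is given by
$$
\frac{L(s,\Pi)\,\zeta(2s)}{L(s+1,\Pi)\,\zeta(2s+1)}\,M_\infty(s),
\qquad L(s,\Pi)=L(f,s+\tfrac{17}2).
$$
Now
$$
(2\pi)^{-s}\Gamma(s)L(f,s)=\int_1^\infty f(it)\,(t^s-t^{18-s})\,\frac{dt}t.
$$
The form $f=\Delta E_6$ is positive at $it$ for $t>1$. So $L(f,9)=0$ and $L'(f,9)>0$. The scalar factor above is therefore holomorphic at $s=\frac12$, with value
$$
c=\frac{L'(f,9)}{2\zeta(2)L(f,10)}\neq0.
$$
Since its constant terms are holomorphic at $s=\frac12$, so is the Eisenstein series \cite[IV.1.9]{mw}. Its value there is a map of Harish-Chandra modules from $I(\frac12)$ to automorphic forms. Let $\eta$ be the image of $\eta_0$. Its constant term along the Siegel parabolic is $\eta_0+c\,\Omega$.

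\begin{proof}[Proof of Proposition~\ref{eisenstein}]
The first assertion follows from (\ref{harmonic}). An automorphic form differs from its constant term along a maximal parabolic by a function that is rapidly decreasing in the corresponding simple root \cite[I.2.10--12]{mw}. Applied to the Klingen parabolic, this gives (2). The Satake parameter at $p$ consists of $p^{\pm1/2}$ and the parameter of $\Pi_p$. The eigenvalue of $T_p$ is $p^{3/2}$ times its trace, which gives (3).

The form $\eta_0+c\,\Omega$ is cuspidal on the Levi subgroup, so it is rapidly decreasing in $y_2/y_1$. The difference $\eta-\eta_0-c\,\Omega$ is thus rapidly decreasing in $y_2/y_1$ and in $y_1$, up to a fixed power of $y_2$. It is therefore $O(y_2^{-m})$ for every $m$. Consequently, as $\operatorname{Im}\tau_1\to\infty$,
$$
h(\tau_1)=\int_{\{\tau_1\}\times\Z\backslash\h_1}\bil{\eta_0+c\,\Omega}{v^7}+o(1)
=c_3\operatorname{Im}\tau_1+c\,c_2L(f,10)+o(1)
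$$
for some constant $c_3$. Here we have used (\ref{symbol}), and the fact that $\tau\mapsto t\tau$ multiplies $\eta_0$ by $t^2$.

On $\H$ the section $v^7$ is flat and of type $(0,0)$. By (1) and (2), $h$ is a harmonic function of $j(\tau_1)\in\C$. It has at most logarithmic growth, so it is constant. Its value must be $c\,c_2L(f,10)\neq0$.
\end{proof}

\section{The Height}

Regard $\eta$ as a form on $\X^{14}$ and set $\etatilde=\alpha^\ast\eta$. This is a real $(8,8)$-form on $U(\C)$, and $dd^c\etatilde=0$.

We use real Deligne--Beilinson cohomology, as described by currents in \cite{jannsen} and \cite[\S5]{bkk}. Let $X'\to X$ be a modification, trivial over $X^\circ$, on which the inverse image $\Sigma'$ of $\Sigma$ is a divisor with normal crossings. Call a smooth form on $X'$ \emph{null} if its pullback to each component of $\Sigma'$ is zero. The complex dual to the null forms computes the Deligne--Beilinson cohomology of $X^\circ$. In particular, a real $dd^c$-closed element of type $(8,8)$ of that complex defines a class in $H^{17}_\D(X^\circ,\R(9))$. Such a class has a smooth representative on $X^\circ$. Its integral over an $8$-cycle with compact support in $X^\circ$ is independent of the representative.

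\begin{lemma}
\label{current}
The form $\etatilde$ defines a class $\gamma\in H^{17}_\D(X^\circ,\R(9))$. The integral of $\gamma$ over an $8$-cycle $Y'$ with compact support in $X^\circ$ is $\int_{Y'\cap U}\etatilde$.
\end{lemma}

\begin{proof}
We may assume that the complement of $U$ in $X'$ has normal crossings. Near a point of $X'$, let $z_k$ be equations of the branches of $\Sigma'$, and let $z'_l$ be equations of the other branches. Set
$$
\rho=1+\sum\big|\log|z_k|\big|,\qquad\rho'=1+\sum\big|\log|z'_l|\big|.
$$
The period matrix, and lifts of the Abel--Jacobi maps $\alpha_i$, are linear in the logarithms of these coordinates up to holomorphic terms. The branches $z'_l=0$ meet generically in $X^\circ$, where the toric rank is one. So their monodromy logarithms are proportional and of rank one. It follows that $y_1\ll\rho$ and $\rho'\ll y_2\ll\rho+\rho'$. It also follows that the derivatives of $\alpha$ along logarithmic vector fields are bounded by a power of $\rho+\rho'$.

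By Proposition~\ref{eisenstein}(2), the coefficients of $\etatilde$, $\partial\etatilde$ and $\bar\partial\etatilde$ in a logarithmic frame are $O(\rho^{A_m}\rho'^{-m})$ for all $m$. The coefficients of a null form are $O(\prod|z_k|^\delta)$ for some $\delta>0$. So $\etatilde$ is integrable against null forms, and the boundary terms in Stokes' formula tend to zero. This proves the first assertion.

Choose a Green form $g'$ of logarithmic type for $Y'$, with compact support in $X^\circ$, and write $dd^cg'+\delta_{Y'}=\omega$. The integral of $\gamma$ over $Y'$ is $\int\etatilde\wedge\omega$. If $\chi$ is a cutoff function that vanishes near $D$, then
$$
\int\chi\etatilde\wedge\omega=\int_{Y'}\chi\etatilde+\int g'\wedge dd^c(\chi\etatilde).
$$
Let $\chi$ tend to $1$, with bounded logarithmic derivatives. By the estimates above, the last term tends to zero.
\end{proof}

\begin{lemma}
\label{green}
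There are a homologically trivial real linear combination $Z'$ of strata contained in $\Sigma$, and a current $g$ on $X(\C)$ with $dd^cg+\delta_{Z'}=0$, whose restriction to $X^\circ$ represents $\gamma$.
\end{lemma}

\begin{proof}
Consider the localization sequence
$$
H^{17}_\D(X,\R(9))\to H^{17}_\D(X^\circ,\R(9))\to
H^\D_{16}(\Sigma,\R(8))\to H^{18}_\D(X,\R(9)).
$$
The third group injects into $H_{16}(\Sigma,\R)$. Indeed, the kernel is the quotient of $H_{17}(\Sigma,\C)$ by $F^{-8}$ and the real classes, and this vanishes because $H_{17}(\Sigma)$ has weights $\ge-17$.

The Betti class of $\gamma$ is a multiple of the class of $d^c\etatilde$. The forms that are rapidly decreasing along $B$ resolve $u_!V$ \cite{borel}. So this class is the image of the class of $d^c\eta$ under
$$
H^3(S^\circ,u_!V)\to H^3(S^\circ,\IC)\to H^{17}(X^\circ).
$$
The class of $d^c\eta$ on the torus $N(\Z)\backslash N(\R)$ is detected by its integral against the flat section $\epsilon^7$. This integral is independent of $y$. By Proposition~\ref{eisenstein}(2) it tends to zero as $y_2/y_1\to\infty$ with $y_1$ fixed, so it vanishes.

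By Lemma~\ref{link}, the image of $\gamma$ in $H_{16}(\Sigma,\R)$ lies in $\Lambda\otimes\R$. So it is the class of a real combination $Z'$ of strata. By exactness, $Z'$ is homologically trivial on $X$, and so has a Green current $g$ with $dd^cg+\delta_{Z'}=0$. The class of $g$ differs from $\gamma$ by an element of $H^{17}_\D(X,\R(9))=H^{8,8}(X,\R)$, which we absorb into $g$.
\end{proof}

Let $Y=\sum[z_i,v]$ be one of the classes of Section~\ref{cycles}. Its \emph{period} is
$$
\per(Y)=\sum_i\int_{z_i}\bil\eta{v^7}.
$$
By Proposition~\ref{eisenstein}, there is a constant $h_0\neq0$ such that
\begin{equation}
\label{periods}
\per(W_j)=h_0,\qquad\per(T_pW_j)=t_ph_0
\end{equation}
for all $j$ and $p$. In particular, the period of $Y$ does not depend on the embedding of $\Qbar$ in $\C$.

\begin{proposition}
\label{height}
If $\per(Y)\neq0$, then $Z(Y)\neq0$ in $\CH^9(X_{\Qbar})$.
\end{proposition}

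\begin{proof}
Represent $Z(Y)$ by a cycle $Y'$ that is supported over $\Cbar$ and defined over a number field $k$. Locally on $\A_2$, the form $\etatilde$ is a sum of products of a $2$-form from the base with a closed $14$-form representing a flat section of $\alpha^\ast V$. So $\int_{Y'\cap U}\etatilde$ depends only on the pairing of $\alpha^\ast V$ with the classes of the general fibers of $Y'\to C$. By Proposition~\ref{theta}(2), applying $\Theta$ does not change this pairing. By Lemmas~\ref{current} and \ref{green},
$$
\int_{Y'_\nu}g=c_4\per(Y)\quad\text{for each }\nu:k\to\C,
$$
where $c_4\neq0$ is a universal constant.

We now use arithmetic intersection theory on the smooth proper stack $X\otimes\mathcal O_k$ \cite{gillet}. Extend $Z'$ to a combination of strata over $\mathcal O_k$, and give it the Green current $g$ at each complex place. The resulting arithmetic cycle $\widehat{Z}'$ has zero curvature. By smooth proper base change, its restriction to each closed fiber is homologically trivial. So it pairs to zero with every vertical cycle and with every class $(0,\varphi)$. Its pairing with an arithmetic extension of $Y'$ therefore depends only on the class of $Y'$ in $\CH^9(X_k)$.

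The closure of $Y'$ in $X\otimes\mathcal O_k$ does not meet $\Sigma$. So the finite places contribute nothing, and the pairing equals
$$
\frac12\sum_\nu\int_{Y'_\nu}g=\frac{c_4}2\,[k:\Q]\per(Y)\neq0.
$$
Thus $Y'$ is non-zero in $\CH^9(X_k)$, and so in $\CH^9(X_{\Qbar})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By (\ref{periods}),
$$
\per(Y_p)=h_0\Big(\sum m_i\Big)\big(t_p-2p(p+1)\big)
=h_0\Big(\sum m_i\Big)\,\frac{a_p-p^8-p^9}{p^7}.
$$
This is non-zero, since $|a_p|\le2p^{17/2}<p^8+p^9$. By Propositions~\ref{line} and \ref{height}, the image of $\Lambda$ in $\CH^9(X_{\Qbar})$ is a line, and it is spanned by $Z(Y_p)$ for every $p$.

Let $Z$ be a generator of $\Lambda$. It is a rational combination of strata contained in $\Sigma$, and it is non-zero in characteristic zero. By Proposition~\ref{modp}, its reduction modulo every prime is zero. Rational Chow groups inject under extension of the ground field, so these statements hold over $\Q$ and $\F_p$.
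\end{proof}

\section{Theorem~\ref{main} implies Theorem~\ref{general}}
\label{gluing}

Let $J_{g,n}\subset R^\ast(\Mbar_{g,n})_\Q$ be the ideal of classes whose reductions modulo all primes vanish. Its elements are homologically trivial. These ideals are preserved by pullback along forgetful maps, which is injective. They are also preserved by pushforward along gluing maps.

Let $n_0$ be minimal such that $J_{2,n_0}\neq0$, and choose a non-zero $Z\in J_{2,n_0}$. By Theorem~\ref{main}, $n_0\le14$. Also $n_0\ge1$, since the Chow ring of $\Mbar_2$ injects into cohomology \cite{canning-larson}.

\begin{lemma}
\label{minimal}
The pullback of $Z$ under every non-trivial gluing map is zero.
\end{lemma}

\begin{proof}
It suffices to treat boundary divisors. The pullback is a sum of exterior products of tautological classes \cite[App.~A]{graber-pand}. If the factors have genus at most one, it vanishes because their tautological rings inject into cohomology \cite{keel,pandharipande,petersen:one}. Otherwise the divisor is $\Mbar_{2,k}\times\Mbar_{0,l}$ with $k<n_0$. Expand the pullback in a basis of $\CH^\ast(\Mbar_{0,l})$. The coefficients lie in $J_{2,k}$, which is zero.
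\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
We use a self-intersection argument like the one in \cite[\S2]{canning}. Let $1\le r\le n_0$, and let $g_1,\dots,g_r$ be distinct positive integers. Attaching tails at $r$ of the markings gives
$$
\xi:\Mbar_{2,n_0}\times\prod_{i=1}^r\Mbar_{g_i,1}\to\Mbar_{g,n_0-r},
\qquad g=2+\sum g_i.
$$
The class $\xi_\ast(Z\times1)$ lies in $J_{g,n_0-r}$. To see that it is non-zero, pull it back by $\xi$, multiply by $\prod\psi_i^{3g_i-3}$, where $\psi_i$ is the cotangent class on the $i$th tail, and push forward to $\Mbar_{2,n_0}$.

By \cite[App.~A]{graber-pand}, the result is a sum over stable trees with two contractions to the graph of $\xi$, in which every edge survives in at least one contraction. The first contraction carries $Z$. By Lemma~\ref{minimal}, only the trees in which $Z$ lies on a single vertex contribute.

If the second contraction puts this vertex in a tail, the term contains the degree of a homologically trivial class, and so vanishes. Suppose that it puts the vertex in the central component. Each of the $r$ branches at the vertex has positive genus, and so contains exactly one edge of the second contraction. The branches carry no markings. By stability, the two contractions have the same edges. As the $g_i$ are distinct, the contractions coincide.

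This one term has the excess class $\prod(-\psi_i-\psi_i')$, where the $\psi_i'$ are the cotangent classes on $\Mbar_{2,n_0}$. It contributes
$$
(-1)^r\prod_{i=1}^r\Big(\int_{\Mbar_{g_i,1}}\psi_i^{3g_i-2}\Big)\,Z
=(-1)^r\prod_{i=1}^r\frac1{24^{g_i}g_i!}\ Z\neq0.
$$
So $J_{g,n_0-r}\neq0$. Taking $r=1$ shows that $J_{g,n_0-1}\neq0$ for all $g\ge3$. Taking $r=n_0$ shows that $J_{g,0}\neq0$ whenever $g\ge2+n_0(n_0+1)/2$, and so whenever $g\ge107$. The remaining cases follow by adding markings.
\end{proof}

\end{document}
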